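\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem*{question*}{Question}
\newtheorem*{notation*}{Notation}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\newtheorem*{remark*}{Remark}
\newenvironment{proofclaim}{\begin{proof}[Proof of Claim]}{\end{proof}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Kb}{\overline{K}}

\title{The geometry of centralisers and\\ the isomorphism problem for $\SL_1(D)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
\emph{A straight line is a line which lies evenly with the points on itself.}\hfill (Euclid)
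\end{quote}
\begin{center}\rule{.7\textwidth}{.5pt}\end{center}

\begin{abstract}
We solve the isomorphism problem for the norm one groups $\SL_1(D)$ of finite-dimensional division algebras, in all degrees and over all fields: the abstract group determines the algebra up to isomorphism or anti-isomorphism. More generally, the conclusion of the Borel--Tits theorem holds for every homomorphism with central kernel and Zariski-dense image from $\SL_1(D)$ to an adjoint simple algebraic group. The proof recovers a projective geometry from cosets of centralisers. As $\SL_1(D)$ is too sparse to carry that geometry, we first force the homomorphism to extend to a larger group.
\end{abstract}

\begin{center}\rule{.7\textwidth}{.5pt}\end{center}
\begin{center}
\S~\ref{S:intro}. Introduction \quad --- \quad \S~\ref{S:A}. Theorem~\ref{t:A} \quad --- \quad \S~\ref{S:B}. Theorem~\ref{t:B}
\end{center}

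\section{Introduction}\label{S:intro}

Two themes of geometric algebra meet in this paper:
\begin{itemize}
\item the rigidity of \emph{abstract} homomorphisms, according to which the group of rational points of a simple algebraic group should remember its field and its algebraic structure;
\item the construction of projective spaces whose points are the elements of a group, and whose lines are read off from commutation.
\end{itemize}
We apply the second to a case of the first where no unipotent elements are available.

\subsection{A theorem and a question}

Throughout, $D$ is a division algebra of finite dimension $n^2>1$ over its centre $k$, and $\SL_1(D)$ is its group of elements of reduced norm $1$.

\paragraph{A group with lines, and one without.}
Deloro and Wiscons \cite{DW} rule out certain groups of finite Morley rank resembling $\mathrm{SO}_3(\mathbb R)$ as follows. They take the elements of the group as points and the cosets of connected centralisers as lines, check that this is a projective space, and coordinatise. Their configuration is modelled on $D^\times/k^\times$ for a quaternion algebra $D$, and their idea is our starting point.

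Two obstacles appear. First, although $D^\times/k^\times$ is a projective space for every $n$, and the line through $1$ and $x$ still centralises $x$, the generic centraliser now has dimension $n-1$. For $n\geq3$ commutation no longer singles out the lines.

The second obstacle is the serious one. The image of $\SL_1(D)$ in $D^\times/k^\times$ contains the point $t-a$ (for $t\in k$) only when $\mathrm{Nrd}(t-a)$ is an $n$th power. If $k=\mathbb Q$ and $a$ has degree $n\geq4$, this happens for finitely many $t$, by Faltings' theorem. So we are given a subgroup of infinite index which barely meets the typical line.

\paragraph{Anisotropic groups.}
The isomorphisms of the groups $\SL_r(D)$ with $r\geq2$ are a classical subject \cite{Die}. Borel and Tits \cite{BT} described the abstract homomorphisms with dense image from any \emph{isotropic} absolutely almost simple group over an infinite field to another absolutely almost simple group. Their method rests on unipotent subgroups, and the anisotropic case has been an open problem since; Weisfeiler's survey \cite{WSurvey} gives the background.

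The results we know for anisotropic groups restrict the field or the group. Real closed fields are treated in \cite{WReal}, and global fields fall under Margulis' superrigidity \cite{Mar}. Over general fields, the closest work is Weisfeiler's, on monomorphisms of forms of $\PGL_2$ \cite{WPGL} and on isomorphisms of groups split by a quadratic extension \cite{WQuad}; see also James \cite{Jam} for unitary groups of certain hermitian forms. A division algebra of degree $n\geq3$ is split by no quadratic extension, and to our knowledge the problem for $\SL_1(D)$ over a general field was open in every such degree.

\paragraph{A theorem.}
We write $[x]$ for the class of $x$ modulo scalars.

\begin{theorem}[``The Embedding Theorem'']\label{t:A}
Let $\Gamma$ be $\SL_1(D)$, or any subgroup of $D^\times$ containing $[D^\times,D^\times]$. Let $H$ be an absolutely simple adjoint algebraic group over a field $K$, and $\rho\colon\Gamma\to H(K)$ a homomorphism with central kernel and Zariski-dense image.

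Then there are a field embedding $\sigma\colon k\to K$ and an isomorphism of algebraic $K$-groups $\iota\colon\PGL_1(D\otimes_\sigma K)\to H$ such that $\rho(x)=\iota[x\otimes1]$ for all $x\in\Gamma$.
\end{theorem}

Nothing is assumed on $n$, on the characteristics, or on the type of $H$. The groups $\SL_1(D)$ are exactly the anisotropic, simply connected groups of inner type $A$, so for embeddings this completes \cite{BT} in that type.

Call a subgroup $\Gamma\leq D^\times$ \emph{thick} if it contains $k^\times$ and an additive translate of every finite subset of $D$. We overcome the second obstacle by showing that $\rho$ always extends to a thick subgroup. The first is dealt with by the following auxiliary statement.

\begin{theorem}\label{t:B}
The conclusion of Theorem~\ref{t:A} holds if $\Gamma$ is instead assumed to be thick.
\end{theorem}

\paragraph{Final remarks.}
The assumption on the kernel cannot be dropped. If $D_0$ has centre $\mathbb Q$ and $D=D_0\otimes\mathbb Q(\!(t)\!)$, then reduction modulo $t$ maps $\SL_1(D)$ onto $\SL_1(D_0)$, and no field embedding accounts for this. We do not treat such homomorphisms, nor the following.

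\begin{question*}
Does Theorem~\ref{t:A} have an analogue for the other anisotropic simply connected groups, starting with special unitary groups of division algebras?
\end{question*}

\subsection{Corollaries}

All three are derived in \S~\ref{s:cor}. The first says that $\SL_1(D)$ is recognised among all almost simple groups over all fields.

\begin{corollary}\label{c:onto}
If $\rho(\Gamma)$ is normal in $H(K)$ in Theorem~\ref{t:A}, then $\sigma$ is onto. In particular, if $\tilde H$ is an absolutely almost simple $K$-group and $\tilde H(K)\simeq\SL_1(D)$, then there is a field isomorphism $k\simeq K$ under which the adjoint group of $\tilde H$ is $\PGL_1(D)$.
\end{corollary}

Next comes the solution of the isomorphism problem; it also describes the automorphisms of $\SL_1(D)$. Let $E$ be another non-commutative division algebra of finite dimension over its centre.

\begin{corollary}\label{c:iso}
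Every group isomorphism $\SL_1(D)\to\SL_1(E)$ has the form $x\mapsto\chi(x)\theta(x)$ for a ring isomorphism $\theta\colon D\to E$, or $x\mapsto\chi(x)\theta(x)^{-1}$ for an anti-isomorphism $\theta$, where $\chi$ is a homomorphism to the centre of $\SL_1(E)$.
\end{corollary}

The last is an anisotropic counterpart of Mal'cev's theorem on elementary equivalence of linear groups.

\begin{corollary}\label{c:elem}
The groups $\SL_1(D)$ and $\SL_1(E)$ are elementarily equivalent if and only if the ring $D$ is elementarily equivalent to $E$ or to $E^{\mathrm{op}}$.
\end{corollary}

\subsection{A guide to what is used}\label{s:guide}

We take the following for granted.
\begin{itemize}
\item \emph{Division algebras} \cite[\S\S~13, 16]{Lam}. The field $k$ is infinite, so $D^\times$ and $[D^\times,D^\times]$ have Zariski-dense images in $\PGL_n(\overline k)$. By Wedderburn's factorisation theorem, $x^n\in k^\times[D^\times,D^\times]$ for all $x\in D^\times$. By the Cartan--Brauer--Hua theorem, a proper division subring of a division ring which is invariant under all inner automorphisms is central.

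\item \emph{Algebraic groups} \cite{Bor,KMRT}. An adjoint group $H$ is the identity component of its automorphism group scheme. The inner forms of $\PGL_m$ are the groups $\PGL_1(A)$ with $A$ central simple, and their isomorphisms come from isomorphisms and anti-isomorphisms of algebras. An element is \emph{strongly regular} if its centraliser is a maximal torus; such elements form a dense open set \cite{SReg}.

\item \emph{Automorphisms.} The group $H(\Kb)$ is simple, and each of its automorphisms is a product of an inner, a graph, and a field automorphism \cite[Theorems~5 and~30]{SLect}. If the automorphism has closed graph in $H\times H$, the field automorphism is constructible, hence an integral power of Frobenius (trivial in characteristic $0$). So in the group of automorphisms with closed graph, taken modulo inner ones, \emph{finite subgroups have order at most $6$}.

\item \emph{Means.} A \emph{mean} on an abelian group is a translation-invariant, finitely additive probability measure defined on all subsets. Limits of uniform measures on F\o lner sets are means.

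\item \emph{The density Hales--Jewett theorem} \cite{FK}. Given a finite set $X$ and $\delta>0$, for large $r$ every subset of $X^r$ of density at least $\delta$ contains a combinatorial line: a set of words which agree outside a non-empty set of positions, and carry on these positions one common letter ranging over $X$.

\item \emph{Ultrapowers.} We use \L o\'s' theorem, and the Keisler--Shelah theorem that elementarily equivalent structures have isomorphic ultrapowers.
\end{itemize}
Several ideas besides that of \cite{DW} are borrowed. The commutation of $x$ with $x+1$ is also the basis of Segev's work on finite quotients of $D^\times$ \cite{Seg}. Ramsey theory was applied to multiplicative subgroups of finite index by Bergelson and Shapiro \cite{BS}. The random choice of generators in \S~\ref{s:impossible} is in the spirit of the theory of cost and rank gradient \cite{Gab,AN}. The construction of an additive map in \S~\ref{s:geometry} follows the usual proof of the fundamental theorem of projective geometry \cite{Art}.

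\section{Theorem~\ref{t:A}}\label{S:A}

This section reduces Theorem~\ref{t:A} to Theorem~\ref{t:B}, whose proof is independent. Here is the plan.
\begin{itemize}
\item We extend $\rho$ as far as it goes and colour $D^\times$ by the cosets of its domain. Different colours give essentially independent conjugates of $\rho$ (\S~\ref{s:extension}).
\item Two lines cannot both show many colours at the same parameter values, as this would contradict a count of transcendence degrees (\S~\ref{s:impossible}).
\item Therefore some colour has positive measure, and the domain is thick (\S~\ref{s:thick}).
\end{itemize}

\subsection{The maximal extension}\label{s:extension}

Let $\rho\colon\Gamma\to H(K)$ be as in Theorem~\ref{t:A}. The centre of $\Gamma$ is $\Gamma\cap k^\times$, and $\rho$ kills it since $H$ is centreless. So we may extend $\rho$ to $\Gamma k^\times$ and assume $\ker\rho=k^\times\leq\Gamma$.

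For $g\in D^\times$ and $x\in\Gamma$ put $\rho_g(x)=\rho(gxg^{-1})$. Let $\Gamma_1\geq\Gamma$ be the group of those $g$ for which $\rho_g=h\rho h^{-1}$ for some $h\in H(\Kb)$. By density $h$ is unique. Conjugation by $h$ preserves the dense set $\rho(\Gamma)$ of $K$-points, so it is defined over $K$, and $h\in H(K)$. Thus $g\mapsto h$ extends $\rho$ to $\Gamma_1$. The kernel is still $k^\times$, because $\Gamma$ has dense image in $\PGL_n(\overline k)$. We replace $\Gamma$ by $\Gamma_1$.

\begin{notation*}
Until the end of \S~\ref{s:thick}, $\ker\rho=k^\times$, and $\rho_g$ is conjugate to $\rho$ only when $g\in\Gamma$. We let $N=\dim H$ and $Q=D^\times/\Gamma$, an abelian group of exponent dividing $n$. The \emph{colour} of $x\in D^\times$ is its image $\bar x\in Q$; the element $0$ has a colour of its own.
\end{notation*}

\begin{proposition}\label{p:independent}
Let $A\leq Q$ be a finite subgroup, and let $s(q)\in D^\times$ have colour $q$ for each $q\in A$. Then there is $A'\subseteq A$ with $|A'|\geq|A|/6$ such that $(\rho_{s(q)})_{q\in A'}\colon\Gamma\to H^{A'}$ has dense image.
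\end{proposition}

\begin{proof}
By Goursat's lemma, the image of $(\rho,\rho_g)$ fails to be dense in $H\times H$ exactly when its closure is the graph of an automorphism $\theta_g$ of $H(\Kb)$. Such elements $g$ form a group $\Gamma_0$, and $g\mapsto\theta_g$ embeds $\Gamma_0/\Gamma$ into the automorphisms with closed graph modulo inner ones. Hence $A_0=A\cap(\Gamma_0/\Gamma)$ has order at most $6$.

Let $A'$ be a transversal of $A_0$ in $A$. The closure of the image of $\Gamma$ in $H(\Kb)^{A'}$ projects onto each pair of factors. As the factors are non-abelian simple groups, it is the whole product.
\end{proof}

\subsection{The impossible colouring}\label{s:impossible}

\begin{proposition}[No double rainbow]\label{p:rainbow}
There is an integer $R$ with the following property. If $a,b\in D$ have distinct minimal polynomials over $k$, there is no $R$-element set $\Sigma\subseteq k\setminus\{a,b\}$ on which $t\mapsto\overline{t-a}$ and $t\mapsto\overline{t-b}$ are both injective.
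\end{proposition}

\begin{proof}\setcounter{claim}{0}
Let $\varepsilon=1/(100N)$. Choose $\ell$ so large that $4N\ell2^{-\ell}\leq1/100$, and that $\ell$ independent trials, each succeeding with probability $\varepsilon^3$, give at least three successes with probability at least $1/2$. Let $R=(2n^\ell+1)^2$, and suppose that $a,b,\Sigma$ form a counterexample. Then $a\notin k$.

Pass to a subset of $\Sigma$ of size $2n^\ell+1$ on which the ratio of the two colours is injective or constant. In it choose $t_1,\dots,t_\ell$ successively so that $u_j=t_j-a$ and $v_j=t_j-b$ satisfy
\[\bar u_j\notin\langle\bar u_1,\dots,\bar u_{j-1}\rangle,\qquad \bar v_j\notin\langle\bar v_1,\dots,\bar v_{j-1}\rangle.\]
This is possible as these subgroups have order at most $n^\ell$. The colours $w_j=\bar v_j/\bar u_j$ are pairwise distinct (\emph{first case}) or all equal (\emph{second case}).

The groups $U=\langle u_1,\dots,u_\ell\rangle$ and $V=\langle v_1,\dots,v_\ell\rangle$ are abelian, and their images $\bar U,\bar V$ in $Q$ have order at least $2^\ell$. Let $A=\bar U\bar V$. Choose sections $s,s'\colon A\to D^\times$ of the colouring such that $s$ maps each coset of $\bar U$ into a single left coset of $U$, and $s'$ does the same for $V$. Put
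\[U_q=s(q)(U\cap\Gamma)s(q)^{-1},\qquad V_q=s'(q)(V\cap\Gamma)s'(q)^{-1}.\]
Each of these groups is generated by $\ell$ elements, and depends only on $q\bar U$, resp.\ $q\bar V$. For $u\in U$ and $v\in V$ we have
\begin{equation}\label{e:sections}
s(q)u\in U_q\,s(q\bar u),\qquad s'(q)v\in V_q\,s'(q\bar v).
\end{equation}

Take $A'$ as in Proposition~\ref{p:independent}, and write $g_q=s(q)\,g\,s'(q)^{-1}$. As $g$ ranges over $\Gamma$, the tuple $(\rho(g_q))_{q\in A'}$ ranges over a dense subset of $H^{A'}$. So in a suitable ultrapower $({}^*D,{}^*\Gamma,{}^*\Kb,\rho)$ we may fix $g\in{}^*\Gamma$ such that
\begin{equation}\label{e:generic}
(\rho(g_q))_{q\in A'}\text{ has transcendence degree }N|A'|\text{ over }\Kb.
\end{equation}

\begin{claim}\label{cl:identity}
There is $y\in{}^*D^\times$ such that for all $j$,
\[v_jyu_j^{-1}=y+g^{-1}u_j^{-1}\qquad\text{and}\qquad ygy=(v_j^{-1}yu_j)\,g\,(v_jyu_j^{-1}).\]
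\end{claim}
\begin{proofclaim}
The linear maps $y\mapsto ya$ and $y\mapsto by$ commute and have no common eigenvalue, so we can solve $ya-by=g^{-1}$. Then $X=yu_j$ and $Y=v_jy$ satisfy $Y=X+g^{-1}$, which is the first equality. Moreover $XgY=XgX+X=YgX$, which is the second.
\end{proofclaim}

We shall use this one relation at every colour. Since ${}^*D^\times/{}^*\Gamma$ is abelian, the following elements lie in ${}^*\Gamma$ for $q\in A$, whatever the colour of $y$:
\begin{gather*}
y^-_q=y^{-1}s'(q)\,y\,s(q)^{-1},\qquad y^+_q=s'(q)\,y\,s(q)^{-1}y^{-1},\\
z_q=y^{-1}s'(q)\,ygy\,s(q)^{-1}y^{-1}.
\end{gather*}
Let $\Delta_0\leq{}^*\Gamma$ be generated by all the groups $U_q$, $V_q$, $yU_qy^{-1}$ and $y^{-1}V_qy$. It needs at most $4\ell2^{-\ell}|A|$ generators. Set
\[e_{j,q}=y^{-1}s'(qw_j)\,(v_j^{-1}yu_j)\,s(q)^{-1},\qquad
f_{j,q}=s'(q)\,(v_jyu_j^{-1})\,s(qw_j)^{-1}y^{-1}.\]
Then Claim~\ref{cl:identity} and \eqref{e:sections} give
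\begin{equation}\label{e:cell}
e_{j,q}\,g_q\,f_{j,q}=z_{qw_j},\qquad
e_{j,q}\in\Delta_0\,y^-_{q/\bar u_j}\,\Delta_0,\qquad
f_{j,q}\in\Delta_0\,y^+_{q\bar v_j}\,\Delta_0.
\end{equation}

Given subsets $S^-,S^+,S^0\subseteq A$, let $\Delta$ be generated by $\Delta_0$, the $y_q^\pm$ for $q\in S^\pm$, and the $z_q$ for $q\in S^0$. Let $F$ be the field generated over $\Kb$ by the coordinates of the points of $\rho(\Delta)$. Counting generators,
\begin{equation}\label{e:trdeg}
\operatorname{trdeg}(F/\Kb)\leq N\bigl(4\ell2^{-\ell}|A|+|S^-|+|S^+|+|S^0|\bigr).
\end{equation}
Say that $j$ \emph{serves} $q$ if $q/\bar u_j\in S^-$, $q\bar v_j\in S^+$ and, in the first case only, $qw_j\in S^0$. Call $q$ \emph{good} if at least three indices serve it.

\begin{claim}\label{cl:good}
If $q$ is good, then $\rho(g_q)$ has transcendence degree less than $N$ over $F$.
\end{claim}
\begin{proofclaim}
When $j$ serves $q$, both $e_{j,q}$ and $f_{j,q}$ are in $\Delta$. In the first case so is $z_{qw_j}$, whence $g_q\in\Delta$.

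In the second case, if $i$ and $j$ serve $q$, then by \eqref{e:cell} the element $g_q$ conjugates $f_{i,q}f_{j,q}^{-1}$ to $e_{i,q}^{-1}e_{j,q}$. Provided $\rho(f_{i,q})\neq\rho(f_{j,q})$, this confines $\rho(g_q)$ to a proper closed subset of $H$ given by equations over $F$.

So suppose that $\rho(f_{j,q})$ is the same for three indices $j$. By our assumption on $\ker\rho$, the three elements $y+g^{-1}u_j^{-1}$ are proportional over ${}^*k$, hence affinely dependent. This gives $\sum c_j(t_j-a)^{-1}=0$ for central $c_j$, not all zero, with $\sum c_j=0$. After clearing denominators, $a$ is a root of a non-zero central polynomial of degree at most $1$. But $a\notin k$.
\end{proofclaim}

\begin{claim}
The configuration is impossible.
\end{claim}
\begin{proofclaim}
By \eqref{e:generic} and Claim~\ref{cl:good}, the number of good $q\in A'$ is at most $\operatorname{trdeg}(F/\Kb)$. Now put each element of $A$ into each of $S^-,S^+,S^0$ independently with probability $\varepsilon$. For fixed $q$ the events ``$j$ serves $q$'' are independent and have probability at least $\varepsilon^3$, so $q$ is good with probability at least $1/2$. Taking expectations in \eqref{e:trdeg},
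\[\tfrac1{12}|A|\leq N(4\ell2^{-\ell}+3\varepsilon)|A|\leq\tfrac4{100}|A|,\]
which is false.
\end{proofclaim}
This proves the proposition.
\end{proof}

\begin{remark*}
Claim~\ref{cl:identity} is a form of Wedderburn's exchange of factors, $(t-a)(t-b)=(t-b')(t-a')$ with $a',b'$ conjugate to $a,b$. What matters is that a single $y$ works for all values of $t$.
\end{remark*}

\subsection{Thickness}\label{s:thick}

\begin{proposition}\label{p:thick}
The group $\Gamma$ is thick.
\end{proposition}

\begin{proof}\setcounter{claim}{0}
Fix a mean $\mu_1$ on $(k,+)$. Define means on $k^d$ by $\mu_d(S)=\int\mu_{d-1}\{y:(x,y)\in S\}\,d\mu_1(x)$.

\begin{claim}
For each $d$ there is $\delta_d>0$ such that, for any affine map $\varphi\colon k^d\to D$, the preimage of some colour class has measure at least $\delta_d$.
\end{claim}
\begin{proofclaim}
Take $\delta_0=1$. Let $\delta=\delta_{d-1}$. Fix a finite $Z\subseteq k$ with $\delta|Z|>2n$ and an integer $r$ with $\delta r/2\geq(R+2)|Z|^2$, and put $\eta=1/(r|Z|)$. We show that $\delta_d=\delta\eta$ works.

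For each $x\in k$ choose a colour $\kappa(x)$ which $\varphi(x,\cdot)$ takes on a set of measure at least $\delta$. If some fibre of $\kappa$ has measure at least $\eta$, we are done. Otherwise we can successively pick $x_1,\dots,x_r\in k$ with
\[\kappa(x_i+z)\neq\kappa(x_j+z)\qquad(i\neq j,\ z\in Z),\]
since at each step the forbidden set has measure less than $1$. By averaging, there is $y\in k^{d-1}$ for which the sets
\[Z_i=\{z\in Z:\varphi(x_i+z,y)\text{ has colour }\kappa(x_i+z)\}\]
satisfy $\sum|Z_i|\geq\delta r|Z|$. Then $|Z_i|\geq\delta|Z|/2>n$ for at least $\delta r/2$ indices $i$. Two of the $Z_i$ meet, so $\varphi(\cdot,y)$ is not constant; write $\varphi(t,y)=(t-a)c$ with $c\neq0$.

The minimal polynomial of $a$ has at most $n$ roots in the field $k(a)$. So whenever $|Z_i|>n$, there are $z,z'\in Z_i$ such that $b=a+z-z'$ is not one of them. Some pair $(z,z')$ occurs for $R+2$ indices $i$. For these put $t_i=x_i+z$, and discard at most two so that $t_i\neq a,b$. The elements $(t_i-a)c$ have the distinct colours $\kappa(x_i+z)$, and the elements $(t_i-b)c$ have the distinct colours $\kappa(x_i+z')$. This contradicts Proposition~\ref{p:rainbow}.
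\end{proofclaim}

Identify $D$ with $k^{n^2}$. As $\{0\}$ is null, some coset $c\Gamma$ has measure $\delta>0$. Let $X\subseteq D$ be finite and non-empty, let $r$ be large, and choose $t_1,\dots,t_r\in k$ with no vanishing non-empty subsum. By averaging, there is $b\in D$ such that $b+\sum t_icx_i\in c\Gamma$ for a proportion at least $\delta$ of the words $(x_i)\in X^r$. A combinatorial line among these words gives $b'+tcX\subseteq c\Gamma$ with $b'\in D$ and $t\in k^\times$. Hence $(tc)^{-1}b'+X\subseteq\Gamma$.
\end{proof}

Theorem~\ref{t:A} now follows from Theorem~\ref{t:B}.

\subsection{Corollaries of Theorem~\ref{t:A}}\label{s:cor}

\begin{proof}[Proof of Corollary~\ref{c:onto}]
View $D$ inside $A=D\otimes_\sigma K$. By assumption $\Gamma K^\times$ is normal in $A^\times$. Hence so is its derived group $[\Gamma,\Gamma]$, which is non-central and contained in $D$. If $A$ were not a division algebra, this normal subgroup would contain a transvection \cite[Chapter~IV]{Art}, and $D$ would have a non-zero nilpotent element. So $A$ is a division algebra, and by Cartan--Brauer--Hua it is generated as a division ring by $[\Gamma,\Gamma]$. Thus $A=D$ and $\sigma$ is onto.

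For the second statement, let $H$ be the adjoint group of $\tilde H$. The field $K$ is infinite, so $\tilde H(K)\to H(K)$ has dense image \cite[18.3]{Bor}. Its kernel is central and its image is normal.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:iso}]
Apply Theorem~\ref{t:A} and Corollary~\ref{c:onto} with $H=\PGL_1(E)$. Then $\iota$ comes from an isomorphism or anti-isomorphism $\theta\colon D\to E$. The given map and $x\mapsto\theta(x)^{\pm1}$ are homomorphisms to $\SL_1(E)$ which agree modulo the centre; their quotient is $\chi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:elem}]
Forming $\SL_1$ commutes with ultrapowers, and $\SL_1(E^{\mathrm{op}})\simeq\SL_1(E)$. Both directions then follow from the Keisler--Shelah theorem and Corollary~\ref{c:iso}.
\end{proof}

\section{Theorem~\ref{t:B}}\label{S:B}

We must recognise lines inside cosets of centralisers. Given three collinear points and a fourth point $y$, one may fix the first and slide the other two towards $y$ while keeping the three collinear: this is Veblen's axiom. We show in \S~\ref{s:alternative} that, in a simple algebraic group, the infinitesimal form of this motion characterises lines up to inversion. In \S~\ref{s:geometry} we produce the motion in a thick group, and coordinatise.

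\subsection{An alternative for commuting pairs}\label{s:alternative}

In this subsection group elements act on the Lie algebra by the adjoint action. Points of $\PGL_m$ are \emph{collinear} if they are so in the projective space of $m\times m$ matrices.

\begin{proposition}\label{p:alternative}
Let $H$ be a simple adjoint group over an algebraically closed field $\Omega$, with Lie algebra $\mathfrak h$. Let $p\neq q$ be regular elements of a maximal torus $T$. Suppose that for every $h\in H(\Omega)$ the system
\begin{equation}\label{e:star}
(ph)\beta=\beta,\qquad(qh)\gamma=\gamma,\qquad(1-q)\beta=(1-p)\gamma
\end{equation}
has a non-zero solution $(\beta,\gamma)\in\mathfrak h^2$.

Then $H\simeq\PGL_m$ for some $m$, and $1,p,q$ are collinear or $1,p^{-1},q^{-1}$ are collinear.
\end{proposition}

\begin{proof}\setcounter{claim}{0}
In rank $1$ there is nothing to prove, so let the root system $\Phi$ have rank at least $2$. The hypothesis is the vanishing of some minors, so it persists over extension fields; \emph{generic} will mean generic over $\Omega$, in such an extension. Write $t_\alpha$ for the value of a root at $t\in T$, and $\alpha(\beta)$ for that of its differential at $\beta\in\mathfrak t=\operatorname{Lie}T$. As $H$ is adjoint, the differentials span $\mathfrak t^*$, and $\Psi=\{\alpha\in\Phi:p_\alpha=q_\alpha\}$ is not all of $\Phi$.

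We need an observation on roots.
\begin{quote}
($\dagger$) The roots outside a proper subgroup $\Lambda_0$ of the root lattice generate the root lattice.
\end{quote}
Indeed, let $\Lambda$ be the group they generate. If a root $\psi\in\Lambda_0$ is not orthogonal to some root $\alpha\notin\Lambda_0$, then one of $\alpha\pm\psi$ is a root outside $\Lambda_0$, so $\psi\in\Lambda$. Thus every root is in $\Lambda$ or orthogonal to $\Lambda$, and $\Phi$ is irreducible.

For a Levi subgroup $L\geq T$ with Lie algebra $\mathfrak l$ and roots $\Phi_L$, let $\mathfrak n$ be the sum of the root spaces outside $\Phi_L$, and $e\in\mathfrak n$ a sum of non-zero vectors, one from each of these spaces. Let $L_0$ be the open set of $\ell\in L$ such that $p\ell$ and $q\ell$ fix no non-zero vector of $\mathfrak n$. It contains a generic element $s$ of $T$, which we fix.

\begin{claim}\label{cl:degenerate}
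For $\ell\in L_0$ there is a non-zero $(\beta,\gamma)\in\mathfrak l^2$ satisfying \eqref{e:star} for $h=\ell$, and also the following equation in $\mathfrak n$:
\begin{equation}\label{e:normal}
(1-q)\bigl((p\ell)^{-1}-1\bigr)^{-1}[e,\beta]=(1-p)\bigl((q\ell)^{-1}-1\bigr)^{-1}[e,\gamma].
\end{equation}
\end{claim}
\begin{proofclaim}
Let $u(\epsilon)$ be a product of root elements acting as $1+\epsilon\operatorname{ad}e$ modulo $\epsilon^2$. For $h=\ell u(\epsilon)$, the system \eqref{e:star} has a power series solution $(\beta+\epsilon\beta'+\cdots,\gamma+\epsilon\gamma'+\cdots)$ with $(\beta,\gamma)\neq0$. The constant term solves \eqref{e:star} for $\ell$, so it lies in $\mathfrak l^2$. At order $\epsilon$ the components in $\mathfrak n$ satisfy
\[\bigl((p\ell)^{-1}-1\bigr)\beta'_{\mathfrak n}=[e,\beta],\qquad\bigl((q\ell)^{-1}-1\bigr)\gamma'_{\mathfrak n}=[e,\gamma],\qquad(1-q)\beta'_{\mathfrak n}=(1-p)\gamma'_{\mathfrak n}.\qedhere\]
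\end{proofclaim}

For $\ell=s$ and $\beta,\gamma\in\mathfrak t$, equation \eqref{e:normal} says that for all $\alpha\notin\Phi_L$,
\begin{equation}\label{e:r}
\alpha(\gamma)=r_\alpha\,\alpha(\beta),\qquad\text{where}\quad r_\alpha=\frac{1-q_\alpha}{1-p_\alpha}\cdot\frac{q_\alpha^{-1}-s_\alpha}{p_\alpha^{-1}-s_\alpha}.
\end{equation}
If $\alpha\in\Psi$ then $r_\alpha=1$. Otherwise $r_\alpha$ is a non-constant M\"obius function of $s_\alpha$, with distinct finite values at $0$ and $\infty$. Taking $L=T$, we see that \eqref{e:r} has a non-zero solution valid for all $\alpha\in\Phi$.

\begin{claim}\label{cl:nonzero}
Any such solution has $\alpha(\beta)\neq0$ for all $\alpha\in\Phi$.
\end{claim}
\begin{proofclaim}
Suppose $\psi(\beta)=0$ for a root $\psi$, so that $\psi(\gamma)=0$ too. Let $\alpha$ be a root not orthogonal to $\psi$. If $\alpha(\beta)=0$ then $\alpha(\gamma)=0$. If not, one of $\alpha\pm\psi$ is a root $\alpha'$, and $r_\alpha=r_{\alpha'}$; as $s_\alpha$ and $s_{\alpha'}$ are algebraically independent, $r_\alpha=1$. Either way $\alpha(\gamma-\beta)=0$. By ($\dagger$), $\gamma=\beta$. Then $\alpha(\beta)=0$ for all $\alpha\notin\Psi$, and ($\dagger$) again gives $\beta=\gamma=0$.
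\end{proofclaim}

\begin{claim}
$\Phi$ is simply laced.
\end{claim}
\begin{proofclaim}
Suppose not. The short roots generate the root lattice, so some short root $\lambda$ is outside $\Psi$. There is a root $\nu$ such that $\nu\pm\lambda$ are both roots. Put $x=s_\lambda$ and $y=s_\nu$, and abbreviate
\[r(x)=r_\lambda,\qquad r_0(y)=r_\nu,\qquad r_+(xy)=r_{\nu+\lambda},\qquad r_-(y/x)=r_{\nu-\lambda}.\]
By \eqref{e:r}, $\nu(\beta)(r_\pm-r_0)=\mp\lambda(\beta)(r_\pm-r)$. Since $\nu(\beta)\neq0$, elimination gives
\[2(rr_0+r_+r_-)=(r+r_0)(r_++r_-).\]

In characteristic $2$ this forces $r_+=r_-$, so both are constant and $\nu\pm\lambda\in\Psi$. Then $(p_\lambda/q_\lambda)^2=1$ and $\lambda\in\Psi$, a contradiction.

In other characteristics set $y=0$. As $r$ is not constant, we get $2r_0(0)=r_+(0)+r_-(0)$ and then $(r_+(0)-r_-(0))^2=0$. So $r_0,r_+,r_-$ agree at $0$, and likewise at $\infty$. If $r_0$ is constant, then so is $r_+$; hence $\nu,\nu+\lambda\in\Psi$ and $\lambda\in\Psi$. If $r_0$ is not constant, setting $x=0$ gives in the same way $r_+(0)=r_-(\infty)$, that is, $r_0(0)=r_0(\infty)$. Both are absurd.
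\end{proofclaim}

Call two roots \emph{adjacent} if they make an angle $\pi/3$. They then span the root system of a Levi subgroup $L$ of type $A_2$, with adjoint quotient $\PGL_3$.

\begin{claim}\label{cl:A2}
The images of $1,p,q$ in $\PGL_3$ are collinear, or their inverses are.
\end{claim}
\begin{proofclaim}
The kernel of $\mathfrak l\to\mathfrak{pgl}_3$ is $\mathfrak z=\{\beta\in\mathfrak t:\alpha(\beta)=0\text{ for all }\alpha\in\Phi_L\}$. If \eqref{e:normal} had a non-zero solution in $\mathfrak z^2$ for generic $\ell\in L$, it would have one for every $\ell\in L_0$, in particular for $s$. That solution would satisfy \eqref{e:r} for all roots, against Claim~\ref{cl:nonzero}. So by Claim~\ref{cl:degenerate}, the system \eqref{e:star} has a non-zero solution in $\mathfrak{pgl}_3^2$ for generic $h=\ell\in\PGL_3$.

Represent $p,q,\ell$ by $3\times3$ matrices, the first two diagonal. For generic $\ell$ the fixed space of $p\ell$ in $\mathfrak{pgl}_3$ has basis $p\ell,(p\ell)^{-1}$, and similarly for $q\ell$. Hence the four matrices
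\begin{align*}
(1-\Ad q)(p\ell)&=pq\,(q^{-1}\ell-\ell q^{-1}),&(1-\Ad q)\bigl((p\ell)^{-1}\bigr)&=(\ell^{-1}q-q\ell^{-1})(pq)^{-1},\\
(1-\Ad p)(q\ell)&=pq\,(p^{-1}\ell-\ell p^{-1}),&(1-\Ad p)\bigl((q\ell)^{-1}\bigr)&=(\ell^{-1}p-p\ell^{-1})(pq)^{-1}
\end{align*}
are linearly dependent modulo scalars. Their diagonals vanish, so they are linearly dependent. This is a closed condition, and therefore holds when $\ell$ is the matrix of a $3$-cycle. The matrices on the left and those on the right then have disjoint supports. So a non-trivial combination of $p^{-1},q^{-1}$, or one of $p,q$, commutes with $\ell$. Being diagonal, it is scalar.
\end{proofclaim}

Let $c_\alpha=(q_\alpha-1)/(p_\alpha-1)\neq0$. Given adjacent roots $\alpha,\alpha'$, choose coordinates in $\PGL_3$ with $\alpha=\varepsilon_2-\varepsilon_1$ and $\alpha'=\varepsilon_3-\varepsilon_1$. The first option of Claim~\ref{cl:A2} is then equivalent to $c_\alpha=c_{\alpha'}$, and we call the pair \emph{positive}. The second is equivalent to $c_{-\alpha}=c_{-\alpha'}$, and we call the pair \emph{negative}. We note three things.
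\begin{itemize}
\item No pair has both signs. Indeed $\alpha\in\Psi$ if and only if $c_\alpha=1$, so $\Psi=-\Psi$ is closed under adjacency, hence empty. And since $c_{-\alpha}=c_\alpha p_\alpha/q_\alpha$, a pair with both signs would give $\alpha-\alpha'\in\Psi$.
\item Among three pairwise adjacent roots, two pairs have the same sign, hence so does the third.
\item The pairs $\{\alpha,\alpha'\}$ and $\{\alpha,\alpha-\alpha'\}$ have opposite signs, because collinearity of $1,p,q$ in $\PGL_3$ is also equivalent to $c_{\varepsilon_1-\varepsilon_2}=c_{\varepsilon_3-\varepsilon_2}$.
\end{itemize}

Suppose that $\Phi$ contains $D_4$, in its usual coordinates, and let $\alpha=\varepsilon_1+\varepsilon_2$. In the sequence
\[\varepsilon_1+\varepsilon_3,\quad\varepsilon_1+\varepsilon_4,\quad\varepsilon_2+\varepsilon_4,\quad\varepsilon_2-\varepsilon_3\]
each root is adjacent to $\alpha$ and to the next. So all four have the same sign with $\alpha$, although the first and last add up to $\alpha$. This is impossible, so $\Phi$ has type $A_{m-1}$.

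The roots $\varepsilon_j-\varepsilon_1$ ($2\leq j\leq m$) are pairwise adjacent, so all their pairs have one sign. Normalise the diagonal matrices $p,q$ to have first entry $1$. Then $q-1$ is a multiple of $p-1$, or $q^{-1}-1$ is a multiple of $p^{-1}-1$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:B}}\label{s:geometry}

\begin{proof}\setcounter{claim}{0}
Thickness gives $D=\Gamma+\Gamma$. So the centre of $\Gamma$ is $k^\times$, and $\ker\rho=k^\times$. Closed subsets of $H$ are taken over $\Kb$.

\begin{claim}
There is a mean $\mu$ on $(D,+)$ such that $\mu(\Gamma)=1$ and $\mu(\rho^{-1}W)=0$ for every proper closed $W\subset H$.
\end{claim}
\begin{proofclaim}
Translating F\o lner sets into $\Gamma$ gives a mean $\mu_0$ with $\mu_0(\Gamma)=1$. Take an ultrafilter on $\Gamma$ containing the preimage of every non-empty open subset of $H$, and let $\mu(S)=\lim_g\mu_0(g^{-1}S)$ along it. This is a mean, and $\mu(\Gamma)=1$.

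Suppose $\mu(\rho^{-1}W)>\delta>0$. The $g\in\Gamma$ with $\mu_0(g^{-1}\rho^{-1}W)>\delta$ then have dense image in $H$. Choose $g_1,g_2,\dots$ among them so that $W_j=\rho(g_j)^{-1}W$ contains no irreducible component of any intersection of earlier $W_i$. Any $\dim H+1$ of the $W_j$ have empty intersection. So $\sum_j\mu_0(\rho^{-1}W_j)\leq\dim H$, although every term exceeds $\delta$.
\end{proofclaim}

\emph{Almost all} will refer to $\mu$. Fix an ultrafilter on $D$ containing the sets of measure $1$, and let $\Omega$ be the corresponding ultrapower of $\Kb$. For $x\in D$, let
\[P(x)\in H(\Omega)\quad\text{be the class of the function}\quad b\mapsto\rho(b+x).\]
By the claim, each $P(x)$ is defined and is generic over $\Kb$. We have thus mapped the whole affine space $D$ into $H(\Omega)$. The points $\rho(a)$, for $a\in\Gamma$, will be points at infinity.

\begin{claim}\label{cl:veblen}
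$H$ has type $A_{m-1}$ for some $m$. For $x\in D$ and $a\in\Gamma$, the points $\rho(a)$, $P(x)$, $P(x+a)$ are distinct, and they or their inverses are collinear.
\end{claim}
\begin{proofclaim}
Fix $y\in\Gamma$ and let $h=\rho(ay^{-1})$. For almost all $b$, the elements $v_b=\rho(by^{-1})$ and $w_b=\rho((b+a)y^{-1})$ are defined and strongly regular; we consider only such $b$. Since $ba^{-1}$ commutes with $ba^{-1}+1$, the point $(v_b,w_b)$ lies on
\[Y_b=\{(v,w)\in H^2:[v,v_b]=[w,w_b]=[vh^{-1},wh^{-1}]=1\}.\]
These closed sets belong to one algebraic family, so they have at most $M$ isolated points for some $M$ independent of $b$. Let $B$ be the set of $b$ for which $(v_b,w_b)$ is isolated.

Now slide: let $b'=b+ty$ with $t\in k^\times$. Then $b'y^{-1}=by^{-1}+t$. So $v_{b'}$ commutes with $v_b$ and has the same centraliser; the same goes for $w_{b'}$ and $w_b$. Hence $Y_{b'}=Y_b$ as sets. Moreover $v_{b'}\neq v_b$, because $by^{-1}\notin k$ and $\ker\rho=k^\times$. It follows that $B$ meets each line $b+ky$ in at most $M$ points. The infinitely many translates $B+ty$ cover each point at most $M$ times, so $\mu(B)=0$.

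For almost all $b$, then, the equations defining $Y_b$ admit a non-zero tangent vector $((1+\epsilon\beta)v_b,(1+\epsilon\gamma)w_b)$, where $\epsilon^2=0$. Written out, they are exactly \eqref{e:star} for $p=\rho(ba^{-1})$ and $q=\rho(ba^{-1}+1)$. For almost all $b$, these two commuting elements are strongly regular and distinct.

By translation invariance and \L o\'s' theorem, the same is true of $p=P(x)\rho(a)^{-1}$ and $q=P(x+a)\rho(a)^{-1}$. These do not depend on $y$. So \eqref{e:star} has a non-zero solution for all $h$ in the dense set $\rho(\Gamma)$, hence for all $h\in H(\Omega)$, and Proposition~\ref{p:alternative} applies.
\end{proofclaim}

Identify $H$ with $\PGL_m$ over the separable closure $K_s$ of $K$. A \emph{$\Gamma$-line} is a set $x+ka$ with $a\in\Gamma$. Call it \emph{direct} if $\rho(a)$ and all the $P(x+ta)$, $t\in k$, are collinear, and \emph{inverse} if their inverses are. The automorphism $X\mapsto{}^tX^{-1}$ exchanges the two notions.

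\begin{claim}
We may assume that all $\Gamma$-lines are direct.
\end{claim}
\begin{proofclaim}
Collinearity of $\rho(a),P(x+ta),P(x+t'a)$ is an equivalence relation between $t$ and $t'$, and so is collinearity of the inverses. By Claim~\ref{cl:veblen} the two relations cover $k\times k$, so one of them is $k\times k$. Thus each $\Gamma$-line is direct or inverse.

Let the matrices $X$ and $C$ lift $P(x)$ and $\rho(a)$, and let $p=XC^{-1}$. Its centraliser in $\PGL_m$ is a torus, so every $P(x+ta)$ lifts to $\Omega[p]C$. For $m=2$ this proves the claim. Let $m\geq3$. On an inverse line the points $P(x+ta)$ have the form $[(p^{-1}+c)^{-1}C]$ with $c\in\Omega$. As $p$ has $m$ distinct eigenvalues, any three of them are linearly independent. In particular no line is of both kinds.

Take $x\in D$ and $a,a'\in\Gamma$ with $\rho(a)\neq\rho(a')$, lifted by $C,C'\in M_m(\Kb)$. The \emph{rows} are the lines $x+t'a'+ka$, and the \emph{columns} are the lines $x+ta+ka'$. By symmetry we may suppose that three rows are direct. Assume that some column is inverse, and take any second column. For $i=1,2$, let $V_i\leq M_m(\Omega)$ be the span of the images of the three points where these rows meet the $i$th column. Let $X_i$ lift the image of the point on the first row, and put $p_i=X_iC'^{-1}$. Then $V_i\subseteq\Omega[p_i]C'$ and $\dim V_1=3$.

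Only scalars commute with both $p_1$ and $CC'^{-1}$. Indeed $p_1$ is generic, and the condition is open. It holds for a diagonal matrix with distinct entries, in a basis where the first column of the non-scalar matrix $CC'^{-1}$ is $(0,1,\dots,1)$.

In particular $C\notin V_1$. The three rows being direct, $V_2+\Omega C=V_1+\Omega C$, a space of dimension $4$. So $\dim(V_1\cap V_2)\geq2$, and $\Omega[p_1]\cap\Omega[p_2]$ contains a non-scalar matrix. It commutes with $p_1$ and $p_2$, hence with $CC'^{-1}\in\Omega p_1+\Omega p_2$: a contradiction.

So all columns are direct, and by the same argument all rows are. Therefore intersecting $\Gamma$-lines are of the same kind. Since $D=\Gamma+\Gamma$, all $\Gamma$-lines are. If they are inverse, we change the identification by $X\mapsto{}^tX^{-1}$.
\end{proofclaim}

\begin{claim}
There is an additive map $f\colon D\to M_m(\Omega)$ with $f(1)=1$ and $[f(a)]=\rho(a)$ for $a\in\Gamma$.
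\end{claim}
\begin{proofclaim}
For a lift $X$ of $P(x)$ and $a\in\Gamma$, let $f_X(a)$ be the unique lift of $\rho(a)$ such that $P(x+a)=[X+f_X(a)]$. Rescaling $X$ rescales $f_X$. We show that the lift $X'=X+f_X(a)$ of $P(x+a)$ satisfies $f_{X'}=f_X$.

Let $c\in\Gamma\setminus ka$. By genericity of $P(x)$, the matrices $X,f_X(a),f_X(c)$ are linearly independent. The point $P(x+a+c)$ lies on the line joining $P(x+a)$ to $\rho(c)$, and on the line joining $P(x+c)$ to $\rho(a)$. So it is $[X+f_X(a)+f_X(c)]$, and $f_{X'}(c)=f_X(c)$.

To reach $c\in k^\times a$, write $a=a_1+a_2$ with $a_1,a_2\in\Gamma\setminus ka$; almost any $a_1$ will do. Two steps as above produce a lift $X''$ of $P(x+a)$ with $f_{X''}=f_X$ outside $ka_1\cup ka_2$. Comparing at a point of $\Gamma$ outside $ka\cup ka_1\cup ka_2$ gives $X''=X'$. So $f_{X'}=f_X$ everywhere.

Choose the lift $X_0$ of $P(0)$ with $f_{X_0}(1)=1$. As $D=\Gamma+\Gamma$, each $P(x)$ has a lift $F(x)$ with $f_{F(x)}=f_{X_0}$, necessarily unique. Then $F(x+a)=F(x)+f_{X_0}(a)$ for $a\in\Gamma$, and $f(x)=F(x)-X_0$ is as required.
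\end{proofclaim}

Say that $a,c\in\Gamma$ are \emph{linked} if $a+c\in\Gamma$ and $\rho(a)\neq\rho(c)$. Given $a$, almost every $c$ is linked to both $a$ and $1$.

\begin{claim}\label{cl:ring}
$f$ is a ring homomorphism. If $A$ is a form of $M_m(\Omega)$ over a subfield $K'$ and every point of $\rho(\Gamma)$ lifts to $A$, then $f(D)\subseteq A$.
\end{claim}
\begin{proofclaim}
Fix $g\in\Gamma$. For $a\in\Gamma$ write $f(ga)=\lambda(a)f(g)f(a)$ with $\lambda(a)\in\Omega^\times$. If $a$ and $c$ are linked, then $f(a)$ and $f(c)$ are linearly independent, and additivity gives $\lambda(a)=\lambda(a+c)=\lambda(c)$. So $\lambda$ is constant, equal to $\lambda(1)=1$. Multiplicativity extends from $\Gamma$ to $D$ by additivity.

Similarly write $f(a)=\kappa(a)f_0(a)$ with $f_0(a)\in A$ and $\kappa(1)=1$. If $a$ and $c$ are linked, the coordinates of $f_0(a+c)$ with respect to $f_0(a),f_0(c)$ lie in $K'$, so $\kappa(a)/\kappa(c)\in K'$. Hence $\kappa$ takes its values in $K'$.
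\end{proofclaim}

It remains to descend to $K$. By Claim~\ref{cl:ring}, $f(D)\subseteq M_m(K_s)$. The $K$-form $H$ gives, for each $\tau\in\operatorname{Gal}(K_s/K)$, an algebraic automorphism $\theta_\tau$ of $\PGL_m$ which agrees on $H(K)$ with the entrywise action of $\tau$. Suppose $m\geq3$, and choose $x$ with $x,x+1\in\Gamma$ and $\rho(x)$ strongly regular. The points $1,\rho(x),\rho(x+1)$ are collinear, and so are their images under $\tau$, while their inverses are not. Hence $\theta_\tau$ is inner; for $m=2$ this is automatic.

So $H=\PGL_1(A)$ for a $K$-form $A$ of $M_m(K_s)$, and $f(D)\subseteq A$ by Claim~\ref{cl:ring} again. Since $\rho(k^\times)=1$, the map $f$ restricts to a field embedding $\sigma\colon k\to K$. The resulting $K$-algebra homomorphism $D\otimes_\sigma K\to A$ is injective because its source is simple, and surjective because $\rho(\Gamma)$ is dense. It induces the required isomorphism $\iota$.

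This proves Theorem~\ref{t:B}, and with it Theorem~\ref{t:A}.
\end{proof}

\begin{center}\rule{.7\textwidth}{.5pt}\end{center}

\end{document}
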